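\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\newcommand{\X}{\mathcal X}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Nn}{\mathbb N}
\newcommand{\her}{\mathrm{Her}}
\newcommand{\mon}{\mathrm{Mon}}
\newcommand{\ch}{\mathrm{ch}}

\title{Tight Bounds on Adjacency Labels for Small Graph Classes:\\ A Proof of the Small Implicit Graph Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An adjacency labeling scheme gives each vertex of a graph a binary string, so that two strings suffice to tell whether their vertices are adjacent. A graph class is small if it has at most $n!\,c^n$ labeled $n$-vertex graphs, for some constant $c$.

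We prove that every hereditary small class has $O(\log n)$-bit adjacency labels. This is the Small Implicit Graph Conjecture of Bonnet, Duron, Sylvester, Zamaraev, and Zhukovskii; the best previous bound was $O(\log^2 n)$. Our scheme works for every class of linear neighborhood complexity, so it also confirms the corresponding conjecture of Dreier and Toru\'nczyk for bounded merge-width.

More generally, a hereditary class with at most $n!\,h(n)^n$ labeled $n$-vertex graphs, where $h\ge2$ is non-decreasing, has labels of size $O(h(n)\log^4h(n)\cdot\log n)$. For slowly growing $h$, this is tight up to the factor $\log^4h(n)$. We also extend the known tight bounds for monotone classes down to the small classes, and remove their sub-multiplicativity hypothesis.
\end{abstract}

\section{Introduction}

Let $\X$ be a \emph{class} of graphs, that is, an isomorphism-closed set of graphs. We write $\X_n$ for its members with vertex set $[n]$, and call $n\mapsto|\X_n|$ its \emph{speed}. An \emph{adjacency labeling scheme of size $b(n)$} for $\X$ has two parts. The encoder gives a $b(n)$-bit label to each vertex of each $G\in\X_n$. The decoder, which does not know $G$, receives two labels and must say whether their vertices are adjacent. These schemes go back to Kannan, Naor, and Rudich~\cite{KNR} and to Muller~\cite{Mul}. A scheme of size $O(\log n)$ is an \emph{implicit representation}. Having one is equivalent to having induced-universal graphs of polynomial size.

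The labels determine the graph, so an implicit representation forces the speed to be $2^{O(n\log n)}$. The Implicit Graph Conjecture~\cite{KNR,Spi} proposed the converse for \emph{hereditary} classes, those closed under induced subgraphs. Hatami and Hatami~\cite{HH} disproved it.

Bonnet, Duron, Sylvester, Zamaraev, and Zhukovskii~\cite{Tight} then studied \emph{monotone} classes, those closed under all subgraphs. They showed that the worst-case label size for monotone classes of speed $2^{O(nf(n))}$ is $\Theta(f(n)\log n)$, provided that $f$ is \emph{decent}. Roughly, this means that $f$ is sub-multiplicative and lies between $\log n$ and $n^{1-\delta}$. They also showed that a monotone class has an implicit representation if it is \emph{small}, i.e., if $|\X_n|\le n!\,c^n$ for a constant $c$. They conjectured that heredity is enough.\footnote{In~\cite{Tight} the conjecture asks for labels of size $O(\frac1n\log|\X_n|)$. The two forms are equivalent, as a hereditary class either has speed $2^{\Omega(n\log n)}$ or has labels of constant size~\cite{SZ,Sch}.}

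\begin{quote}
(\emph{Small Implicit Graph Conjecture}.) Hereditary small classes have $O(\log n)$-bit labels.
\end{quote}

The conjecture was known for classes of bounded twin-width~\cite{Tww} and for small classes that exclude a biclique as a subgraph~\cite{BDSZ}. For all hereditary small classes, a theorem of Alon~\cite{Alon} gives labels of size $n^{1-\varepsilon}$. Bonnet, Duron, Sylvester, and Zamaraev~\cite{BDSZ} lowered this to $O(\log^3n)$. Recently, Sylvester, Zamaraev, and Zhukovskii~\cite{SZZ} reached $O(\log^2n)$ by proving that these classes have linear neighborhood complexity. The last two schemes use a vertex order, due to Welzl~\cite{Wel}, in which every neighborhood is a union of few intervals. They store the endpoints of these intervals, at a cost of $\log n$ bits each.

\subsection{Our contribution}

Our main result settles the conjecture.

\begin{theorem}\label{th:small}
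Every hereditary small class admits an $O(\log n)$-bit adjacency labeling scheme.
\end{theorem}

The scheme needs less than smallness. Call a graph $G$ \emph{$c$-linear} if
\[
|\{N(v)\cap A: v\in V(G)\}|\le c|A|\qquad\text{for every non-empty }A\subseteq V(G).
\]
A class has \emph{linear neighborhood complexity} if, for some $c$, all its graphs are $c$-linear.

\begin{theorem}\label{th:linear}
For every integer $c\ge2$, the $c$-linear graphs admit an adjacency labeling scheme of size $O(c\log^2c\cdot\log n)$. The implied constant is absolute, the decoder does not depend on $c$, and encoding and decoding take polynomial time.
\end{theorem}

This is optimal up to the factor $\log^2c$. Indeed, graphs of maximum degree at most $c-1$ are $c$-linear, and counting them gives the lower bound $\Omega(c\log n)$ for large $n$.

Bonamy and Geniet~\cite{BG} proved that classes of bounded merge-width, and classes of bounded flip-width, have linear neighborhood complexity. We obtain the following statement, which Dreier and Toru\'nczyk~\cite{DT} conjectured for merge-width (see also~\cite{Var}).

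\begin{corollary}
Every class of bounded merge-width or bounded flip-width has an implicit representation.
\end{corollary}

Likewise, graphs of twin-width at most $t$ are $2^{O(t)}$-linear~\cite{BFLP}. They therefore have labels of size $2^{O(t)}\log n$, whereas the bound in~\cite{Tww} is doubly exponential in $t$.

Theorem~\ref{th:small} follows from Theorem~\ref{th:linear} and the theorem of~\cite{SZZ}. We prove a quantitative version of the latter (Theorem~\ref{th:speed}), which takes us beyond small classes. Theorem~\ref{th:small} is the case of constant $h$ in part (i) below.

\begin{theorem}\label{th:her}
Let $h:\Nn\to[2,\infty)$ be non-decreasing.
\begin{enumerate}[(i)]
\item Every hereditary class with $|\X_n|\le n!\,h(n)^n$ for all $n$ admits a labeling scheme of size $O(h(n)\log^4h(n)\cdot\log n)$.
\item If $h(n^2)=O(h(n))$, then some hereditary class with $|\X_n|\le n!\,(O(h(n)))^n$ requires labels of more than $h(n)\log n$ bits for all large $n$.
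\end{enumerate}
\end{theorem}

Our last result joins the two labeling theorems of~\cite{Tight} into one. Call a non-decreasing function $f:\Nn\to[1,\infty)$ \emph{tame} if there are $\delta\in(0,1)$ and $C\ge1$ such that, whenever $2\le k\le n$,
\begin{equation}\label{eq:tame}
f(n)\le C\,(n/k)^{1-\delta}f(k)
\qquad\text{and}\qquad
\frac{\log f(n)}{\log n}\le C\,\frac{f(k)}{\log k}.
\end{equation}

\begin{theorem}\label{th:mon}
Let $f$ be tame. Every monotone class of speed at most $n!\,2^{O(nf(n))}$ admits a labeling scheme of size $O(f(n)\log n)$. Some such class requires labels of more than $f(n)\log n$ bits for all large $n$.
\end{theorem}

If $f(n)=\Omega(\log n)$, then the factor $n!$ is absorbed, and the second condition in~\eqref{eq:tame} follows from the first. The first holds for every decent $f$ (taken to be at least $1$), as one sees by writing $n=k\cdot(n/k)$. So Theorem~\ref{th:mon} contains the lower bound of~\cite[Theorem~1.4]{Tight}. It goes further in two ways. Tame functions may be far from sub-multiplicative: one can have $f(k)=\log k$ and $f(k^2)\ge\sqrt k$ for infinitely many $k$. Also, a non-decreasing $f\ge1$ is tame whenever $f(n)/\log n$ is non-increasing, which covers speeds between small and factorial.

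\subsection{Proof outline and techniques}

\paragraph{Each neighborhood is described by a thin tree.}
We construct nested sets $A_0\subseteq\dots\subseteq A_L$ with $L=O(\log n)$, and partition the vertices by their neighborhoods in each $A_j$. The parts form a tree. The neighborhood of a vertex $x$ is described by a subtree $T(x)$ with $O(c\log c)$ nodes on each level. Every leaf of $T(x)$ also lies in $T(x')$ for all $x'$ that share a part with $x$ a few levels further down.

Partitions of this kind underlie definable merge-width~\cite{Var}. One of our rules for building them resembles the closure lemma of Drange et al.~\cite{Dra}.

\paragraph{Both endpoints can afford the same name.}
As in the schemes of~\cite{Tww,Var}, the decoder descends a tree of partitions. Those schemes rely on nodes having boundedly many children. Ours may have very many, so $x$ cannot afford to name the nodes of $T(x)$. We name \emph{pairs} of nodes instead. Each pair gets two ranks, one from the viewpoint of each endpoint, and is named after the smaller. By the leaf property, the total cost for $x$ telescopes along the parts that contain $x$. Telescoping of this type is familiar from tree labels~\cite{TZ}. When the descent ends, each endpoint proposes an answer, and a double counting argument shows that few extra bits decide between them.

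\paragraph{Many neighborhoods give many graphs.}
Following~\cite{SZZ}, we find a subgraph with few automorphisms and count its extensions. The idea originates in the bounded-degree spanning trees of~\cite{Tight}. Our construction of this subgraph is different. It uses a minimal set system and a merging process in the style of Bor\r{u}vka's algorithm, and the whole argument loses only logarithmic factors.

\paragraph{Random graphs give the lower bounds.}
We use the counting method of Hatami and Hatami~\cite{HH} with sparse random graphs, as in~\cite{Unw,Tight}. A single first-moment bound on connected subgraphs controls the speed in both the hereditary and the monotone case.

\subsection{Discussion}

Theorem~\ref{th:small} is sharp in two senses. First, the constant in $O(\log n)$ must depend on the class~\cite{Unw}. Second, smallness cannot be relaxed to $|\X_n|\le n!\,h(n)^n$ for large $n$, for any $h$ tending to infinity. To see this, apply Theorem~\ref{th:mon} to an unbounded tame $f=o(\log h)$, or diagonalize over the classes of~\cite{Unw}.

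We do not determine the exact dependence on $c$ in Theorem~\ref{th:linear}, or on $h$ in Theorem~\ref{th:her}.

\begin{question}
Do $c$-linear graphs admit labels of size $O(c\log n)$, with an absolute implied constant?
\end{question}

\subsection{Organization}

Section~\ref{sec:def} fixes notation. Section~\ref{sec:labels} proves Theorem~\ref{th:linear} and uses no outside results. Section~\ref{sec:speed} bounds neighborhood complexity in terms of speed, and deduces Theorems~\ref{th:small} and~\ref{th:her}(i). Section~\ref{sec:lower} proves Theorems~\ref{th:her}(ii) and~\ref{th:mon}.

\section{Standard definitions and notation}\label{sec:def}

Logarithms are binary, and $[n]=\{1,\dots,n\}$. For real $0<t\le m$, a set with at most $m$ elements has at most $(em/t)^t$ subsets of size at most $t$.

\paragraph{Graphs.}
Graphs are finite and simple. For a graph with vertex set $V$, let $M(x,y)=1$ if $x$ and $y$ are adjacent, and $M(x,y)=0$ otherwise; in particular, $M(x,x)=0$. For $A\subseteq V$, let $\Pc(A)$ be the partition of $V$ in which $y$ and $y'$ share a part exactly when $N(y)\cap A=N(y')\cap A$. A vertex $x$ \emph{splits} $Q\subseteq V$ if $M(x,\cdot)$ is not constant on $Q$. Thus $\Pc(A\cup\{x\})$ arises from $\Pc(A)$ by cutting in two each part that $x$ splits, and a vertex of $A$ splits no part of $\Pc(A)$. A \emph{transversal} of a partition is a set with exactly one element in each part.

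\paragraph{Graph classes.}
The classes $\her(\M)$ and $\mon(\M)$ consist of the graphs isomorphic to an induced subgraph, respectively a subgraph, of a member of $\M$.

\paragraph{Set systems.}
For $\F\subseteq2^A$ and $B\subseteq A$, let $\F_B=\{S\cap B:S\in\F\}$. The set $B$ is \emph{shattered} if $\F_B=2^B$. The \emph{VC dimension} of $\F$ is the largest size of a shattered set. An \emph{edge of $\F$ in direction $a$} is a pair $\{S,S\cup\{a\}\}\subseteq\F$ with $a\notin S$. There are exactly $|\F|-|\F_{A\setminus\{a\}}|$ of these.

\begin{lemma}[Haussler, Littlestone, and Warmuth~\cite{HLW}]\label{lem:hlw}
A finite set system $\F$ of VC dimension at most $d$ has at most $d|\F|$ edges in total.
\end{lemma}

\section{Linear neighborhood complexity gives an implicit representation}\label{sec:labels}

Fix an integer $c\ge2$ and a $c$-linear graph with vertex set $V$, where $|V|=n\ge2$. Then $|\Pc(A)|\le1+c|A|$ for every $A\subseteq V$. Let $w$ be the least positive integer with $w\ge16c\log(2ew)$, and put
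\[
W=w+8c,\qquad s=\lceil\log_4(8c)\rceil,\qquad L=\lfloor\log_4n\rfloor+1.
\]
So $W=O(c\log c)$, $s=O(\log c)$, and $4^L>n$.

\subsection{Construction of nested partitions}

\begin{lemma}\label{lem:hier}
There are sets $\emptyset=A_0\subseteq A_1\subseteq\dots\subseteq A_L=V$ and transversals $R_j$ of the partitions $\Pc_j=\Pc(A_j)$ with the following properties, where $A_j=V$ for $j>L$.
\begin{enumerate}[(i)]
\item For $j\le L$, every vertex splits at most $8c$ parts of $\Pc_j$.
\item For $j<L$, every vertex $x$ satisfies
\[
\sum_{Q\in\Pc_j}\min\bigl\{|Q\cap R_{j+1}\cap N(x)|,\ |(Q\cap R_{j+1})\setminus N(x)|\bigr\}\le w.
\]
\item For $j\le L$, we have $R_j\subseteq A_{j+s}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with $A_L=V$, with $A_j=\emptyset$ for $j<L$, and with arbitrary transversals $R_j$ of $\Pc(A_j)$. As long as possible, choose $j<L$ and $x\notin A_j$ to which one of these rules applies:
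\begin{enumerate}
\item $x$ splits more than $8c$ parts of $\Pc(A_j)$;
\item $x$ violates the inequality in (ii) for the current $A_j$ and $R_{j+1}$;
\item $j\ge s$ and $x\in R_{j-s}$;
\item $j\ge1$ and $x\in A_{j-1}$.
\end{enumerate}
Insert $x$ into $A_j$, and extend $R_j$ to a transversal of the refined partition. The sets only grow, so the process stops. At that point the sets $A_j$ are nested and (i)--(iii) hold, because vertices of $A_j$ split no part of $\Pc(A_j)$. It remains to prove that $A_0$ is still empty.

Let $a_j$ be the final size of $A_j$. We fix $j<L$ and count the insertions into $A_j$ under each rule. Rule~1 creates more than $8c$ new parts each time, and at most $ca_j$ new parts are ever created. So it is used at most $a_j/8$ times. Rule~3 is used at most $1+ca_{j-s}$ times if $j\ge s$, and Rule~4 at most $a_{j-1}$ times if $j\ge1$.

For Rule~2, let $\varphi(t)=t\log t$ on $[0,2w]$, with $\varphi(0)=0$, and continue $\varphi$ along its tangent for $t\ge2w$. This function is convex, and $0\le\varphi(t)\le t\log(2ew)$ for integers $t\ge0$. By convexity, $\varphi(a+b)-\varphi(a)-\varphi(b)$ is non-decreasing in each of $a,b\ge0$. It equals $2a$ when $a=b\le w$. Hence
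\begin{equation}\label{eq:phi}
\varphi(a+b)-\varphi(a)-\varphi(b)\ge2\min\{a,b,w\}.
\end{equation}
Let $R$ be the \emph{final} value of $R_{j+1}$, and follow the potential $\sum_{Q\in\Pc(A_j)}\varphi(|Q\cap R|)$ as $A_j$ grows. It starts at no more than $|R|\log(2ew)$, is never negative, and never increases by~\eqref{eq:phi}. When Rule~2 is used, the sum in (ii) exceeds $w$. This remains true when the current $R_{j+1}$ is replaced by its superset $R$. By~\eqref{eq:phi}, the potential then drops by at least $2w$. So the number of uses of Rule~2 is at most
\[
\frac{|R|\log(2ew)}{2w}\le\frac{1+ca_{j+1}}{32c}.
\]

Now let $\theta=\max_{0\le j\le L}a_j/4^j$. If the maximum is attained at $L$, then $\theta=n/4^L<1$. Otherwise it is attained at some $j<L$. Add the bounds for Rules 1--4 at this $j$ and divide by $4^j$. This gives
\[
\theta\le\frac\theta8+\Bigl(\frac1{32c}+\frac\theta8\Bigr)+\frac{1+c\theta}{4^s}+\frac\theta4\le\frac{5\theta}8+\frac5{32c},
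\]
and again $\theta<1$. Thus $a_0<1$, that is, $A_0=\emptyset$.
\end{proof}

\subsection{Thin trees}

The partitions $\Pc_0,\dots,\Pc_L$ form a rooted tree. Its \emph{nodes} at level $j$ are the parts of $\Pc_j$, and the parent $Q^-$ of a node $Q$ at level $j\ge1$ is the part of $\Pc_{j-1}$ containing it. Equal sets at different levels count as different nodes. The root is $V$. We write $x_j$ for the node at level $j$ containing the vertex $x$, and put $x_j=x_L$ for $j>L$.

For a vertex $x$ and a node $Q$ at level $j<L$, the \emph{default} $\beta(x,Q)$ is the majority value of $M(x,\cdot)$ on the non-empty set $Q\cap R_{j+1}$, with ties resolved as $0$. At level $L$, the function $M(x,\cdot)$ is constant on $Q$, and $\beta(x,Q)$ is its value. Let $T(x)$ consist of the root and of all other nodes $Q$ such that
\[
M(x,y)\ne\beta(x,Q^-)\quad\text{for some }y\in Q.
\]

\begin{lemma}\label{lem:thin}
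The following hold for all $x,y\in V$.
\begin{enumerate}[(i)]
\item $T(x)$ is closed under taking parents, and has at most $W$ nodes on each level.
\item If $j<L$ and $y_{j+1}\notin T(x)$, then $M(x,y)=\beta(x,y_j)$.
\item If $Q$ is a leaf of $T(x)$ at level $j\ge1$, then $Q\in T(x')$ for every $x'\in x_{j+s}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The default on a node is always a value that $M(x,\cdot)$ takes there. So if $Q\in T(x)$ is not the root, then $x$ splits $Q^-$. Every node split by $x$ lies in $T(x)$, and thus $Q^-\in T(x)$. At level $j\ge1$, at most $8c$ nodes are split by $x$. For any other node $Q\in T(x)$ at this level, the unique $r\in Q\cap R_j$ satisfies
\begin{equation}\label{eq:minority}
M(x,r)\ne\beta(x,Q^-).
\end{equation}
By Lemma~\ref{lem:hier}(ii), at most $w$ elements of $R_j$ do so. This proves (i). Part (ii) is immediate from the definition.

In (iii), the function $M(x,\cdot)$ is constant on $Q$, by (ii) or because $j=L$. So~\eqref{eq:minority} holds. Both of its sides depend on $x$ only through $N(x)\cap R_j$. As $R_j\subseteq A_{j+s}$, it also holds for every $x'\in x_{j+s}$, which gives $Q\in T(x')$.
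\end{proof}

\subsection{Short names for pairs of nodes}

A \emph{pair} is an ordered pair $(P,Q)$ of nodes at the same level, possibly with $P=Q$. Its \emph{children} are the pairs $(P',Q')$ where $P'$ is a child of $P$ and $Q'$ is a child of $Q$. Its \emph{weight} is
\[
u(P,Q)=|\{x\in P:Q\in T(x)\}|.
\]
For each pair, fix a list of its children in order of non-increasing weight. Let $\rho(P',Q')\ge1$ be the position of the child $(P',Q')$ in this list. The \emph{name} of a pair at level at least $1$ is
\[
\pi(P,Q)=\min\{2\rho(P,Q)-1,\ 2\rho(Q,P)\}.
\]

\begin{lemma}\label{lem:names}
Distinct children of a pair have distinct names. Moreover, $\pi(P,Q)$ and $\pi(Q,P)$ are both at most $2\rho(P,Q)$.
\end{lemma}

\begin{proof}
An odd name of a child $(P',Q')$ of $(P,Q)$ gives its position among the children of $(P,Q)$. An even name gives the position of $(Q',P')$ among the children of $(Q,P)$. Either way, the name determines the child. The bounds follow from the definition.
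\end{proof}

The next lemma is the central estimate.

\begin{lemma}\label{lem:cost}
For every vertex $x$,
\[
\sum_{j=1}^L\ \sum_{\substack{Q\in T(x)\\ \text{at level }j}}\log\rho(x_j,Q)\le WL\log W+W(s+1)\log n.
\]
\end{lemma}

\begin{proof}
The total weight of the children of $(P,Q)$ is the number of ways to choose $z\in P$ and a child of $Q$ in $T(z)$. By Lemma~\ref{lem:thin}(i), this is at most $Wu(P,Q)$. So every child $(P',Q')$ of positive weight satisfies
\begin{equation}\label{eq:rank}
\rho(P',Q')\le W\,\frac{u(P,Q)}{u(P',Q')}.
\end{equation}

Partition the non-root nodes of $T(x)$ into downward paths, each ending at a leaf of $T(x)$. Take one such path $Q_{i+1},\dots,Q_j$, indexed by level, and let $Q_i$ be the parent of $Q_{i+1}$. Each weight $u(x_t,Q_t)$ with $i\le t\le j$ counts $x$, and so is positive. We have $u(x_i,Q_i)\le|x_i|$, and Lemma~\ref{lem:thin}(iii) gives $u(x_j,Q_j)\ge|x_{j+s}|$. Multiplying~\eqref{eq:rank} along the path yields
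\[
\sum_{t=i+1}^j\log\rho(x_t,Q_t)\le(j-i)\log W+\log\frac{|x_i|}{|x_{j+s}|}=(j-i)\log W+\sum_{t=i+1}^{j+s}\lambda_t,
\]
where $\lambda_t=\log(|x_{t-1}|/|x_t|)\ge0$.

Now sum over the paths. They have at most $WL$ nodes in total. A path that contributes $\lambda_t$ has a node at one of the levels $t-s,\dots,t$. The paths are disjoint, so at most $W(s+1)$ of them contribute $\lambda_t$. Finally, $\sum_t\lambda_t\le\log n$.
\end{proof}

\subsection{Deciding between two defaults}

Let $\ch(x,Q)\le W$ be the number of children of $Q$ in $T(x)$. For a pair $(P,Q)$ at level $j<L$ and a bit $b$, put
\[
X_b(P,Q)=\{x\in P:\beta(x,Q)=b\}.
\]
Fix a list $\Lambda_b(P,Q)$ of the children $P'$ of $P$ that meet $X_b(P,Q)$, in non-decreasing order of
\[
\min\{\ch(x,Q):x\in P'\cap X_b(P,Q)\}.
\]

\begin{lemma}\label{lem:conflict}
Let $(P,Q)$ be a pair at level $j<L$, let $x\in X_b(P,Q)$, and let $y\in X_{1-b}(Q,P)$. Let $p$ be the position of $x_{j+1}$ in $\Lambda_b(P,Q)$, and $q$ the position of $y_{j+1}$ in $\Lambda_{1-b}(Q,P)$. Then $q\le2\,\ch(x,Q)$ or $p\le2\,\ch(y,P)$.
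\end{lemma}

\begin{proof}
From each of the first $p$ entries of $\Lambda_b(P,Q)$, choose a vertex $x'\in X_b(P,Q)$ with $\ch(x',Q)\le\ch(x,Q)$. The order of the list makes this possible. Likewise, from each of the first $q$ entries of $\Lambda_{1-b}(Q,P)$, choose $y'\in X_{1-b}(Q,P)$ with $\ch(y',P)\le\ch(y,P)$.

Each of the $pq$ choices of $x'$ and $y'$ satisfies $y'_{j+1}\in T(x')$ or $x'_{j+1}\in T(y')$. Otherwise Lemma~\ref{lem:thin}(ii) would give $b=M(x',y')=1-b$. The vertices $y'$ lie in distinct children of $Q$, so the first alternative holds at most $\ch(x,Q)$ times for each $x'$. Symmetrically, the second holds at most $\ch(y,P)$ times for each $y'$. Hence $pq\le p\,\ch(x,Q)+q\,\ch(y,P)$, and one of the two summands is at least $pq/2$.
\end{proof}

\subsection{The labeling scheme}

\begin{proof}[Proof of Theorem~\ref{th:linear}]
\emph{Encoder.} The label of $x$ contains the shape of the rooted tree $T(x)$, written as a string of parentheses. For each node $Q\in T(x)$, at level $j$ say, it also contains:
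\begin{enumerate}[(a)]
\item the bit $b=\beta(x,Q)$;
\item if $j\ge1$, the names $\pi(x_j,Q)$ and $\pi(Q,x_j)$, in this order;
\item if $j<L$, the number $\min\{p,2W+1\}$, where $p$ is the position of $x_{j+1}$ in $\Lambda_b(x_j,Q)$;
\item if $j<L$, a string of $2\,\ch(x,Q)$ bits, whose $t$-th bit is $1$ exactly when $\Lambda_{1-b}(Q,x_j)$ has a $t$-th entry and this entry is in $T(x)$.
\end{enumerate}
A positive integer $t$ is written with $O(1+\log t)$ bits in a fixed prefix-free code.

\emph{Size.} The tree $T(x)$ has at most $WL+1$ nodes. So its shape and the fields (a) and (d) take $O(WL)$ bits in total, and the fields (c) take $O(WL\log W)$ bits. By Lemmas~\ref{lem:names} and~\ref{lem:cost}, the fields (b) take $O(WL\log W+Ws\log n)$ bits. The sum is $O(c\log^2c\cdot\log n)$. Within this bound we may append a unique identifier and pad all labels to the same length.

\emph{Decoder.} Given the labels of $x$ and $y$, the decoder walks down both trees from their roots. The invariant at level $j$ is that $y_j\in T(x)$ and $x_j\in T(y)$, and that the decoder has located these two nodes in the labels.

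For each child $Q'$ of $y_j$ in $T(x)$, it reads $\pi(x_{j+1},Q')$ from the label of $x$. For each child $P'$ of $x_j$ in $T(y)$, it reads $\pi(P',y_{j+1})$ from the label of $y$. All these are names of children of the pair $(x_j,y_j)$. By Lemma~\ref{lem:names},
\[
\pi(x_{j+1},Q')=\pi(P',y_{j+1})\quad\Longleftrightarrow\quad Q'=y_{j+1}\text{ and }P'=x_{j+1}.
\]
If there is such a match, the decoder moves to the two matching children, and the invariant is kept. Otherwise it stops.

Suppose that it stops at level $j$. It reads $b=\beta(x,y_j)$ and $b'=\beta(y,x_j)$. If $j=L$, then $M(x,y)=b=b'$. If $j<L$, then
\begin{equation}\label{eq:stop}
y_{j+1}\notin T(x)\qquad\text{or}\qquad x_{j+1}\notin T(y).
\end{equation}
By Lemma~\ref{lem:thin}(ii), the first alternative implies $M(x,y)=b$, and the second implies $M(x,y)=b'$. So if $b=b'$, the decoder outputs this bit.

If $b\ne b'$, then $j<L$, and Lemma~\ref{lem:conflict} applies to the pair $(x_j,y_j)$. In its notation, $q\le2\,\ch(x,y_j)$ or $p\le2\,\ch(y,x_j)$. The right-hand sides are visible from the shapes of the trees and are at most $2W$. Hence the fields (c) let the decoder find an inequality that holds, together with the exact value of its left-hand side. By symmetry, say it is the first. The $q$-th bit of field (d) at the node $y_j$ of $T(x)$ tells whether $y_{j+1}\in T(x)$. If $y_{j+1}\notin T(x)$, the answer is $b$. Otherwise the second alternative in~\eqref{eq:stop} holds, and the answer is $b'$.

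The decoder never uses $c$. The process of Lemma~\ref{lem:hier} makes at most $nL$ insertions, and all other objects can be computed directly from their definitions. So both algorithms run in polynomial time.
\end{proof}

\section{Hereditary small classes admit an implicit representation}\label{sec:speed}

In this section we prove the following quantitative form of the theorem of~\cite{SZZ}.

\begin{theorem}\label{th:speed}
Let $h\ge2$, and let $G$ be a graph with $|\her(\{G\})_N|\le N!\,h^N$ for every $N$. Then $G$ is $O(h\log^2h)$-linear, with an absolute implied constant.
\end{theorem}

\subsection{A subfamily with few automorphisms}

Let $c\ge2$ be an integer and let $A$ be a finite non-empty set. A family $\F\subseteq2^A$ is \emph{$c$-rich} if it has at least $c$ edges in each direction $a\in A$. It is \emph{$c$-critical} if, in addition, no $\F_B$ with $\emptyset\ne B\subsetneq A$ is $c$-rich on $B$.

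\begin{lemma}\label{lem:core}
Let $\F\subseteq2^A$ be $c$-critical and of VC dimension at most $d$, and let $m=|A|$. Then some $\F^0\subseteq\F$ with $|\F^0|\le4m$ is preserved by at most $(4e^2dc^3)^{2m}$ permutations of $A$.
\end{lemma}

\begin{proof}
For each $a\in A$, fix distinct edges $E(a,i)=\{S(a,i),S(a,i)\cup\{a\}\}$ in direction $a$, where $i\in[c]$. A \emph{link} is a triple $(a,i,i')\in A\times[c]^2$ with $i\ne i'$. Its \emph{source} is $a$, and its \emph{target} is the non-empty set $S(a,i)\triangle S(a,i')$.

For every $\emptyset\ne K\subsetneq A$, some link has its source outside $K$ and its target inside $K$. Indeed, otherwise put $B=A\setminus K$. For each $a\in B$, the $c$ sets $S(a,i)\cap B$ would be distinct, and $\F_B$ would be $c$-rich.

We grow a forest of rooted trees on $A$, starting with isolated vertices. While there are at least two trees, take a smallest one, with vertex set $K$. Choose a link $(a,i,i')$ with source outside $K$ and target inside $K$. Make the root of this tree a child of $a$, by an arc labeled $(i,i')$. We say that the link and the arc belong to \emph{round} $\lfloor\log|K|\rfloor$. After a link is used, its source and target lie in one tree, so it is never used again. Hence, in the final tree, the arcs leaving any one vertex have distinct labels.

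The round number never decreases. Let $\Gamma_\ell$ be the forest formed by the arcs of rounds less than $\ell$. If round $\ell$ occurs, all trees of $\Gamma_\ell$ have at least $2^\ell$ vertices. A tree created during this round has at least $2^{\ell+1}$ vertices, so every tree chosen in this round is a tree of $\Gamma_\ell$. Thus the set $U_\ell$ of links of round $\ell$ has size at most $m/2^\ell$. Moreover:
\begin{quote}
$(*)$ The arc of a link in $U_\ell$ goes from its source to the root of the tree of $\Gamma_\ell$ that contains its target.
\end{quote}

Let $I$ consist of the indexed edges $(E(a,i),i)$ and $(E(a,i'),i')$, over all used links $(a,i,i')$. Let $\F^0$ consist of the sets occurring in these edges. Then $|I|\le2m$ and $|\F^0|\le4m$. The group of permutations of $A$ that preserve $\F^0$ acts on indexed edges of $\F^0$ and on links, leaving the indices unchanged. We claim that only the identity fixes $\Sigma=(I,U_0,U_1,\dots)$.

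Suppose that $\gamma$ fixes $\Sigma$. An element of $I$ is determined by its direction and index. So $\gamma(S(a,i))=S(\gamma(a),i)$ whenever $(E(a,i),i)\in I$. Consequently, $\gamma$ maps the target of each $(a,i,i')\in U_\ell$ to the target of $(\gamma(a),i,i')\in U_\ell$. By $(*)$ and induction on $\ell$, it preserves each rooted forest $\Gamma_\ell$ with its arc labels. In particular, it preserves the final tree. It therefore fixes the root and, as outgoing labels are distinct, every other vertex. This proves the claim.

So the order of the group equals the size of the orbit of $\Sigma$. By Lemma~\ref{lem:hlw}, the family $\F^0$ has at most $4dm$ edges, and thus at most $4dcm$ indexed edges. Hence $I$ has at most $(2edc)^{2m}$ images. The number of images of $(U_0,U_1,\dots)$ is at most
\[
\prod_{\ell\ge0}(ec^22^\ell)^{m/2^\ell}=(2ec^2)^{2m}.
\]
Multiplying the two bounds completes the proof.
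\end{proof}

\subsection{Counting extensions}

\begin{proof}[Proof of Theorem~\ref{th:speed}]
Let $c$ be an integer larger than a suitable absolute constant, and suppose that $G$ is not $(c+2)$-linear. We show that $c/\log^2c=O(h)$. This is false when $c$ is a large enough constant multiple of $h\log^2h$, so the theorem follows.

Take a non-empty $Z\subseteq V(G)$ with $|\Pc(Z)|>(c+2)|Z|$. The family $\mathcal H=\{N(v)\cap Z:v\notin Z\}$ has more than $c|Z|+1$ members. Let $B\subseteq Z$ be minimal with $|\mathcal H_B|>c|B|+1$. Then $B\ne\emptyset$, and $|\mathcal H_B|-|\mathcal H_{B\setminus\{a\}}|>c$ for each $a\in B$. So $\mathcal H_B$ is $c$-rich. If it shatters a set of size $t\ge1$, then it shatters a proper subset of $B$ of size $t-1$, and minimality gives $2^{t-1}\le c(t-1)+1$. As $c$ is large, its VC dimension is at most $d=\lceil2\log c\rceil$.

Let $A\subseteq B$ be a minimal non-empty set for which $\F=\mathcal H_A$ is $c$-rich, and let $m=|A|$. Then $\F$ is $c$-critical and has VC dimension at most $d$. Lemma~\ref{lem:hlw} gives $|\F|\ge cm/d$. Take $\F^0$ from Lemma~\ref{lem:core}. For each $S\in\F$, fix a vertex $v_S\notin Z$ with $N(v_S)\cap A=S$.

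Put $q=dm$ and $N=m+|\F^0|+q$. Consider all bijections
\[
\psi:[N]\to A\cup\{v_S:S\in\F^0\cup\F^1\},\qquad\text{where }\F^1\subseteq\F\setminus\F^0\text{ and }|\F^1|=q.
\]
Since $|\F\setminus\F^0|\ge cm/(2d)\ge q$, there are at least $N!\,(c/(2d^2))^q$ of them. Pulling back the edges of $G$ along $\psi$ gives a graph in $\her(\{G\})_N$.

Suppose that $\psi$ and $\psi'$ give the same graph, the same preimage of $A$, and the same preimage of $\{v_S:S\in\F^0\}$. Then $\psi'\psi^{-1}$ is an isomorphism between induced subgraphs of $G$, and it restricts to a permutation $\gamma$ of $A$. It must send each $v_S$ in its domain to $v_{\gamma(S)}$. So $\gamma$ preserves $\F^0$, and $\psi'$ is determined by $\psi$ and $\gamma$. There are at most $3^N$ choices for the two preimages. Therefore
\[
N!\,h^N\ge\frac{N!\,(c/(2d^2))^q}{3^N(4e^2dc^3)^{2m}}.
\]
We have $c^m\le2^{dm}\le2^N$ and $N-q\le5m$. Thus the denominator is $2^{O(N)}$, and replacing the exponent $q$ by $N$ changes the numerator by a factor $2^{O(N)}$. Taking $N$-th roots gives $c/d^2=O(h)$, as required.
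\end{proof}

\begin{proof}[Proof of Theorems~\ref{th:her}(i) and~\ref{th:small}]
Let $G\in\X_n$. Since $\X$ is hereditary and $h$ is non-decreasing, we have $|\her(\{G\})_N|\le N!\,h(n)^N$ for all $N$. By Theorem~\ref{th:speed}, the graph $G$ is $c$-linear for an integer $c=O(h(n)\log^2h(n))$. Theorem~\ref{th:linear} now gives labels of size $O(h(n)\log^4h(n)\cdot\log n)$, with one decoder for all $n$. For a small class, $h$ can be taken constant.
\end{proof}

\section{Tight bounds on labeling schemes beyond small classes}\label{sec:lower}

\subsection{Ingredients for the lower bounds}

A connected graph with $k$ vertices and $k-1+r$ edges has \emph{excess} $r$. We use two elementary counts.

\begin{lemma}\label{lem:count}
\begin{enumerate}[(i)]
\item Up to isomorphism, at most $4^kk^{2r}$ connected $k$-vertex graphs have excess at most $r$.
\item Let $g$ be non-decreasing. If, for every $k$, a hereditary class has at most $g(k)^k$ connected $k$-vertex graphs up to isomorphism, then its speed is at most $n!\,(2g(n))^n$.
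\end{enumerate}
\end{lemma}

\begin{proof}
For (i), choose one of at most $4^k$ unlabeled trees. Then add $\lfloor r\rfloor$ vertex pairs as edges, ignoring loops and repetitions. For (ii), choose the sequence of component sizes in at most $2^n$ ways, then the components, and then a labeling.
\end{proof}

\begin{lemma}\label{lem:random}
Let $\delta\in(0,1)$, let $1\le f(n)=O(n^{1-\delta})$, and put $d=d(n)=16f(n)/\delta$. For every large $n$, there is a set $\M_n$ of at most $n^d$ graphs on $[n]$ with the following properties.
\begin{enumerate}[(i)]
\item $\M_n$ has no labeling scheme with labels of at most $f(n)\log n$ bits.
\item For all $k$ and $r$, each $G\in\M_n$ has at most $n^5(ed)^k(k^2d/n)^r/r!$ connected $k$-vertex subgraphs of excess $r$.
\item For every $\eta>0$, a connected $k$-vertex subgraph of a member of $\M_n$ has excess at most
\[
\max\Bigl\{en^\eta\,\frac{k^2d}n,\ \frac1\eta\Bigl(5+\frac{k\log(ed)}{\log n}\Bigr)\Bigr\}.
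\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p=d/n$, so $p\le n^{-\delta/2}$ for large $n$. In the random graph $G(n,p)$, the expected number of connected $k$-vertex subgraphs of excess $r$ is at most
\[
\binom nk k^{k-2}\binom{k^2}rp^{k-1+r}\le n(ed)^k\frac{(k^2p)^r}{r!}.
\]
There are at most $n^3$ relevant pairs $(k,r)$. By Markov's inequality, the bounds in (ii) all hold with probability at least $1-1/n$. By Chebyshev's inequality, there are at least $dn/4$ edges with probability $1-o(1)$. Let $\mu$ be the distribution $G(n,p)$ conditioned on these two events, and put $u=n^{f(n)}$. Under $\mu$, each graph on $[n]$ has probability at most $2p^{dn/4}\le2u^{-2n}$.

For labels of $\lfloor f(n)\log n\rfloor$ bits, there are at most $2^{u^2}$ decoding functions. Each represents at most $u^n$ graphs on $[n]$, whose total probability is at most $2u^{-n}\le1/2$. Draw $\lfloor u^2\rfloor+1\le n^d$ independent samples from $\mu$. By the union bound, with positive probability no decoding function represents them all. Such a set of samples satisfies (i) and (ii).

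For (iii), suppose that a subgraph has excess $r\ge en^\eta k^2d/n$. Since $r!\ge(r/e)^r$, part (ii) gives $1\le n^5(ed)^kn^{-\eta r}$. Taking logarithms yields the second bound.
\end{proof}

Below, unions of the sets $\M_n$ range over all sufficiently large $n$. Implied constants may depend on $h$ or $f$, but not on $k$ or $n$.

\subsection{Hereditary classes}

\begin{proof}[Proof of Theorem~\ref{th:her}(ii)]
Iterating $h(n^2)=O(h(n))$ gives a constant $\alpha\ge0$ such that
\begin{equation}\label{eq:slow}
h(n)=O\bigl((\log n/\log k)^\alpha\,h(k)\bigr)\qquad(2\le k\le n).
\end{equation}
In particular, $h(n)=O(\log^\alpha n)$. Apply Lemma~\ref{lem:random} with $f=h$ and $\delta=1/2$, and let $\X=\her(\bigcup_n\M_n)$. The lower bound on labels is Lemma~\ref{lem:random}(i). By Lemma~\ref{lem:count}(ii), it remains to show that $\X$ has at most $(O(h(k)))^k$ connected graphs on $k\ge2$ vertices, up to isomorphism. Each of them is an induced subgraph of some $G\in\M_n$ with $n\ge k$.

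\emph{Case 1: $k\ge n^{1/8}$.} A connected induced subgraph of $G$ is determined by any of its spanning trees. By Lemma~\ref{lem:random}(ii) with $r=0$, the set $\M_n$ contributes at most $n^{d+5}(ed)^k$ graphs. By~\eqref{eq:slow}, we have $d=O(h(k))$ and $n^{d+5}=2^{O(k)}$. There are at most $k^8$ values of $n$, so the total is $(O(h(k)))^k$.

\emph{Case 2: $k<n^{1/8}$.} Use Lemma~\ref{lem:random}(iii) with $\eta=1/2$. Its first term is less than $1$, as $n$ is large. So the excess $r$ satisfies
\[
k^{2r}\le k^{20}(ed)^{4\xi k},\qquad\text{where }\xi=\frac{\log k}{\log n}<\frac18.
\]
If $\xi\le1/\log(ed)$, then $(ed)^{4\xi}\le16$. Otherwise~\eqref{eq:slow} gives $h(k)=\Omega(d/\log^\alpha(ed))$, and so $(ed)^{4\xi}\le\sqrt{ed}=O(h(k))$. Either way, $k^{2r}\le(O(h(k)))^k$, uniformly in $n$. By Lemma~\ref{lem:count}(i), all values of $n$ together contribute $(O(h(k)))^k$ graphs in this case.
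\end{proof}

\subsection{Monotone classes}

\begin{proof}[Proof of Theorem~\ref{th:mon}]
\emph{Lower bound.} Taking $k=2$ in~\eqref{eq:tame} shows that $f(n)=O(n^{1-\delta})$. Apply Lemma~\ref{lem:random}, and let $\X=\mon(\bigcup_n\M_n)$. As before, it suffices to show that the members of the sets $\M_n$ together have at most $2^{O(kf(k))}$ connected subgraphs on $k\ge2$ vertices, up to isomorphism. For $n\ge k$, tameness gives
\begin{equation}\label{eq:use}
\frac{kd}n=O\bigl((k/n)^\delta f(k)\bigr)\qquad\text{and}\qquad\frac{\log(ed)\log k}{\log n}=O(f(k)).
\end{equation}

\emph{Case 1: $k\ge n^{1-\delta/2}$.} Here $n\le k^2$ and $d\log n=O(k)$. By~\eqref{eq:use}, both $kd/n$ and $\log(ed)$ are $O(f(k))$. Summing Lemma~\ref{lem:random}(ii) over $r$, we see that $\M_n$ contributes at most
\[
n^{d+5}(ed)^ke^{k^2d/n}=2^{O(kf(k))}
\]
graphs. There are at most $k^2$ values of $n$.

\emph{Case 2: $k<n^{1-\delta/2}$.} Now~\eqref{eq:use} gives $kd/n=O(n^{-\delta^2/2}f(k))$. By Lemma~\ref{lem:random}(iii) with $\eta=\delta^2/4$, the excess $r$ satisfies
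\[
r\log k=O\Bigl(n^{-\delta^2/4}\,kf(k)\log k+\log k+k\,\frac{\log(ed)\log k}{\log n}\Bigr)=O(kf(k)),
\]
uniformly in $n$. By Lemma~\ref{lem:count}(i), there are $2^{O(kf(k))}$ such graphs in total.

\emph{Upper bound.} This part is a direct consequence of~\cite[Lemmas~3.3 and~3.4]{Tight}. They show that if $H$ has minimum degree $t\ge1000$, then $|\mon(\{H\})_k|\ge k!\,2^{kt/3}$ for some $1\le k\le|V(H)|$. Let $\X$ be monotone with speed at most $n!\,2^{O(nf(n))}$, and let $G\in\X_n$. As $f$ is non-decreasing, every subgraph of $G$ has minimum degree $O(f(n))$. So the vertices of $G$ can be ordered with $O(f(n))$ later neighbors each. As in~\cite{KNR}, each vertex stores its own position and those of its later neighbors, using $O(f(n)\log n)$ bits.
\end{proof}

\end{document}
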